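\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\Mod}{\textup{Mod}}
\newcommand{\Sp}{\textup{Sp}}
\newcommand{\Tor}{\textup{Tor}}
\newcommand{\gr}{\textup{gr}\,}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\et}{\textup{\'et}}

\begin{document}

\title{Congruence towers of moduli spaces \\ and mod $p$ homology of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be an orientable surface of genus $g$ with $n$ punctures such that $d=3g-3+n>0$, and let $p$ be a prime. We show that along the pro-$p$ tower of the level $p$ mapping class group of $S$ the normalized mod $p$ Betti numbers tend to zero in every degree except $d$, where they tend to the absolute value of the Euler characteristic. Thus the Singer property and L\"uck approximation hold modulo $p$ in this tower. For closed surfaces of genus at least $3$ the degrees from $2g-1$ to $4g-5$ had remained open. In suitable congruence towers we obtain a power saving that grows with the distance from the middle degree. We also prove that every cohomology class of degree larger than $d$ with finite coefficients vanishes on a subgroup of finite index. The proofs combine an affine period map for a finite cover of moduli space with Scholze's perfectoid Siegel varieties.
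\end{abstract}

\section{Introduction and main results}

This paper concerns the mod $p$ homology of finite covers of moduli spaces of Riemann surfaces. Our main result, Theorem C, says that in pro-$p$ towers this homology is asymptotically concentrated in the middle degree. We first fix notation and describe what is known.

Let $S=S_{g,n}$ be an orientable surface of genus $g$ with $n$ punctures, and assume that $d=d(S):=3g-3+n>0$. We write $\Mod_S$ for the group of mapping classes which preserve the orientation and each puncture. It acts properly on the Teichm\"uller space $\mathcal T(S)$, a contractible complex manifold of dimension $d$. If $\Gamma\subset\Mod_S$ is torsion free and of finite index, then $\Gamma\backslash\mathcal T(S)$ is a smooth algebraic variety and a classifying space for $\Gamma$.

In many respects $\Mod_S$ resembles a non-uniform arithmetic lattice. Building on work of Ivanov \cite{Iv}, Leuzinger \cite{Le} gave a precise reduction theory for it. He decomposed moduli space into a compact thick part and finitely many thin parts, showed that its asymptotic cone has dimension $d$ (see also \cite{FM}), and suggested $d$ as the $\mathbb Q$-rank of $\Mod_S$. Cohomology, however, extends beyond this number. By Harer \cite{Ha}, the virtual cohomological dimension of $\Mod_S$ is $4g-5$ if $n=0$ and $4g-4+n$ if $g,n>0$. Congruence subgroups even have a great deal of cohomology in the top degree \cite{FP}. Our first theorem shows that, with finite coefficients, everything above degree $d$ disappears in finite covers.

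\vspace{2ex}

\noindent{\bf Theorem A} {\bf (Vanishing above the $\mathbb Q$-rank)} {\it Let $\Gamma\subset\Mod_S$ have finite index, let $V$ be a finite $\Gamma$-module, and let $i>d$. Then every class in $H^i(\Gamma;V)$ restricts to zero on some finite index subgroup of $\Gamma$.}

\vspace{2ex}

The same assertion for all $i>0$ would say that $\Mod_S$ is \emph{good} in the sense of Serre \cite[I.2.6]{Se}. Goodness is known for $g\le 2$ (see \cite{Od}) and is, as far as we know, open for $g\geq 3$. Theorem A establishes it above the middle degree in every genus.

To state a quantitative result we need a supply of congruence subgroups. A finite regular cover $\widetilde S\to S$ with deck group $G$ will be called \emph{strongly ramified} if it corresponds to a characteristic subgroup of $\pi_1(S)$ and every homotopically non-trivial simple loop on $S$ has order at least $4$ in $G$. Loops around punctures are included. Such covers exist (Lemma \ref{cover}). Let $\Sigma$ be the closed surface obtained by filling in the punctures of $\widetilde S$. For $\Gamma\subset\Mod_S$ and $k\geq3$ put
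$$
\Gamma[k]:=\{f\in\Gamma\mid \text{some lift of $f$ to $\Sigma$ acts trivially on } H_1(\Sigma;\mathbb Z/k)\}.
$$
These \emph{Prym levels} are of the kind introduced by Looijenga \cite{Lo}. We fix a prime $p$, write $b_i(\cdot):=\dim H_i(\,\cdot\,;\Fp)$, and denote by $\chi(\Gamma)$ the rational Euler characteristic. It is non-zero for finite index subgroups of $\Mod_S$ by \cite{HZ}.

\vspace{2ex}

\noindent{\bf Theorem B} {\bf (Power saving in congruence towers)} {\it

\textup{(1)} Fix a strongly ramified cover of $S$ and a finite index subgroup $\Gamma\subset\Mod_S$. Put $v_m:=[\Gamma:\Gamma[p^m]]$. Then, as $m\to\infty$,
\begin{align*}
b_i(\Gamma[p^m])&=O\big(p^{-m|i-d|}\,v_m\big)\quad\text{for } i\neq d,\\
b_d(\Gamma[p^m])&=|\chi(\Gamma)|\,v_m+O\big(p^{-m}\,v_m\big).
\end{align*}

\textup{(2)} Let $S$ be closed and let $\Mod_S(k)$ be the kernel of the action of $\Mod_S$ on $H_1(S;\mathbb Z/k)$. Then for $i<d$
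$$
b_i(\Mod_S(p^m))=O\big(p^{-m(d-i)}\,[\Mod_S:\Mod_S(p^m)]\big).
$$}

Theorem B leads to a statement in which no auxiliary cover appears.

\vspace{2ex}

\noindent{\bf Theorem C} {\bf (The Singer property modulo $p$)} {\it Let $\Gamma\subset\Mod_S$ be a finite index subgroup which acts trivially on $H_1(S;\Fp)$. Let $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ be normal subgroups of $p$-power index such that every normal subgroup of $p$-power index in $\Gamma$ contains some $\Gamma_j$. Then
$$
\lim_{j\to\infty}\frac{b_i(\Gamma_j)}{[\Gamma:\Gamma_j]}=
\begin{cases}|\chi(\Gamma)|&\text{if } i=d,\\ 0&\text{if } i\neq d.\end{cases}
$$
Moreover, in every degree $i$ the $p$-primary torsion subgroup of $H_i(\Gamma_j;\mathbb Z)$ is generated by $o([\Gamma:\Gamma_j])$ elements.}

\vspace{2ex}

One may take $\Gamma_{j+1}=\Gamma_j^p[\Gamma_j,\Gamma_j]$. By a theorem of Paris \cite{Pa}, every chain as in Theorem C has trivial intersection.

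With rational coefficients the limit formula is known. McMullen \cite{Mc} proved that moduli space is K\"ahler hyperbolic. By \cite{Gr} and \cite{CG} its $L^2$-Betti numbers therefore vanish outside degree $d$, and L\"uck's approximation theorem \cite{Lu} applies. This analytic argument gives no upper bounds modulo $p$. Indeed, Avramidi, Okun and Schreve \cite{AOS} found closed aspherical manifolds whose mod $p$ homology grows linearly outside the middle degree.

For mapping class groups the strongest earlier result we know is due to Abert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG}. For closed surfaces they prove sublinear growth in degrees $i\le 2g-2$, a range dictated by the connectivity of the complex of curves. For $g\geq 3$ this leaves the degrees $2g-1\le i\le 4g-5$ undecided.

\vspace{1ex}

\noindent{\bf Remark}. Within its range of degrees the result of \cite{ABFG} is stronger than Theorem C. It holds for all Farber sequences, and it bounds the order of the torsion subgroup. We do not obtain either of these refinements in the remaining degrees.

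\vspace{1ex}

The proofs have three ingredients. In Section 2 we show that the period map of a strongly ramified cover is an \emph{affine} and quasi-finite morphism from a finite cover of moduli space to a Satake compactification. The ordinary period map forgets where the nodes of a stable curve lie, whereas a cover branched at the nodes remembers them. This use of branched covers goes back to Kodaira and Parshin.

In Section 3 we combine this with Scholze's theorem that Siegel varieties become perfectoid at infinite level \cite{S3}. Scholze used his theorem to bound the completed cohomology of Shimura varieties, as conjectured by Calegari and Emerton \cite{CE}. The closest predecessor of Theorem A is the work of Reinecke \cite{Re}. He extended Scholze's vanishing argument to constructible sheaves and applied it to the ordinary period map. For the moduli space of smooth curves this gave vanishing at infinite level above Harer's bound $4g-5$. The affine period map is what lowers the bound to $d$.

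In Section 4 we pass from infinite to finite level by means of Iwasawa algebras, in the manner of \cite{CE} and \cite{BLLS}, and prove Theorems B and C.

\vspace{1ex}

\noindent{\bf Notation}. Cohomology has coefficients in $\Fp$ unless stated otherwise. Constants implied by $O(\cdot)$ may depend on all the data except the level $m$. Varieties are complex and not necessarily connected. For constructible sheaves we identify \'etale and singular cohomology.

\section{Prym levels and their period maps}

In this section we construct the morphism on which all three theorems rest.

\subsection{Strongly ramified covers}

\begin{lemma}\label{cover}
For every prime $p$ there is a strongly ramified cover of $S$ whose deck group is a $p$-group.
\end{lemma}

{\it Proof}. Put $\pi:=\pi_1(S)$. Up to homeomorphisms of $S$ there are only finitely many non-trivial simple loops. Let $\gamma_1,\ldots,\gamma_r\in\pi$ represent them. The group $\pi$ is torsion free and residually a finite $p$-group. So it has a normal subgroup of $p$-power index which contains none of the elements $\gamma_j,\gamma_j^2,\gamma_j^3$. Since $\pi$ is finitely generated, this subgroup has finitely many images under $\textup{Aut}(\pi)$. Their intersection defines the required cover. \hfill$\Box$

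\vspace{2ex}

Fix any strongly ramified cover, with deck group $G$ and associated closed surface $\Sigma$. The genus $h$ of $\Sigma$ is at least $2$ by the Riemann--Hurwitz formula. Every homeomorphism of $S$ lifts to $\Sigma$. Let $\Lambda\subset\Mod_\Sigma$ consist of the classes of all lifts of elements of $\Mod_S$. By \cite{BH} and \cite{MH} there is an exact sequence
$$
1\longrightarrow G\longrightarrow\Lambda\longrightarrow\Mod_S\longrightarrow1,
$$
and lifting complex structures identifies $\mathcal T(S)$, holomorphically and equivariantly, with the fixed point set of $G$ in $\mathcal T(\Sigma)$.

Let $\Gamma\subset\Mod_S$ have finite index and let $k\geq3$. The level $k$ subgroup $\Mod_\Sigma(k)$ is torsion free, so it meets $G$ trivially. Hence every element of $\Gamma[k]$ has a unique lift in $\Mod_\Sigma(k)$, and this lift commutes with $G$. We regard $\Gamma[k]$ as a subgroup of $\Mod_\Sigma(k)$ in this way. It is torsion free, and it is normal of finite index in $\Gamma$. Its action on $H_1(\Sigma;\mathbb Z)$ is a representation
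$$
\rho:\Gamma[k]\longrightarrow\Sp_{2h}(\mathbb Z).
$$
If $k$ divides $k'$, then $\Gamma[k']$ is the kernel of $\rho$ modulo $k'$.

Put $M(k):=\Gamma[k]\backslash\mathcal T(S)$, and let $\mathcal M_h(k):=\Mod_\Sigma(k)\backslash\mathcal T(\Sigma)$ be the variety of curves of genus $h$ with level $k$ structure. The image of $\mathcal T(S)$ in $\mathcal M_h(k)$ is a connected component of the fixed locus of $G$, hence a smooth closed subvariety. It is the quotient of $\mathcal T(S)$ by the centralizer of $G$ in $\Mod_\Sigma(k)$ (compare \cite{GH}), and this centralizer contains $\Gamma[k]$ with finite index. By the Riemann existence theorem, $M(k)$ is a smooth variety of dimension $d$ and $M(k)\to\mathcal M_h(k)$ is a finite morphism.

\subsection{The period map on the thin parts}

Let $\overline{\mathcal M}_h$ be the coarse Deligne--Mumford compactification of $\mathcal M_h$. Let $\mathcal A_h^*$ and $\mathcal A_h(k)^*$ be the Satake compactifications of the moduli spaces of principally polarized abelian varieties of dimension $h$, without level structure and with level $k$ structure. The Torelli map extends to a morphism
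$$
t:\overline{\mathcal M}_h\longrightarrow\mathcal A_h^*
$$
which sends a stable curve to the product of the Jacobians of the components of its normalization (see \cite{Na}, \cite{CV}). Let $Z\subset\overline{\mathcal M}_h$ be the closure of the image of $M(k)$.

\begin{lemma}\label{limits}
Let $C$ be a stable curve which represents a point of $Z$, and let $C'$ be a component of its normalization. Then $C'$ has genus at least $2$, and every point of $C'$ over a node of $C$ is fixed by a non-trivial automorphism of $C'$.
\end{lemma}

{\it Proof}. The moduli space of admissible $G$-covers is proper \cite{ACV}. So $C$ is the stable model of a curve $C_0$, where $C_0\to B$ is an admissible $G$-cover of a stable $n$-pointed curve of genus $g$, and is a limit of covers of the topological type of $\Sigma\to\Sigma/G$. Topologically, $B$ arises from $S$ by pinching a possibly empty multicurve, and $C_0$ arises from $\Sigma$ by pinching its preimage.

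Let $C'$ be a component of the normalization of $C_0$. It is a regular branched cover, with some deck group $H\subset G$, of a component $B'$ of the normalization of $B$. Let $g'$ be the genus of $B'$ and $s$ the number of its special points, that is, of marked points and points over nodes. The branching order at a special point is the order in $G$ of the corresponding simple loop on $S$, so it is at least $4$. Therefore
$$
\chi(C')\le|H|\,\big(2-2g'-\tfrac34 s\big).
$$
Since $B$ is stable, we have $s\geq3$ if $g'=0$ and $s\geq1$ if $g'=1$. In all cases the right hand side is negative. Thus $C'$ has genus at least $2$. In particular $C_0$ is already stable and $C=C_0$. Finally, a point of $C'$ over a node has a stabilizer of order at least $4$ in $H$. \hfill$\Box$

\begin{proposition}\label{affine}
The period map $\varphi:M(k)\to\mathcal A_h(k)^*$, which assigns to a point the Jacobian of the corresponding complex structure on $\Sigma$, is affine and quasi-finite.
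\end{proposition}

{\it Proof}. We first show that $t|_Z$ has finite fibres. Let $C$ represent a point of $Z$. A principally polarized abelian variety is uniquely a product of indecomposable ones, and Jacobians are indecomposable. By Lemma \ref{limits} the normalization of $C$ has no rational component. Hence, by Torelli's theorem, $t(C)$ determines this normalization up to isomorphism. Each of its components has a finite automorphism group, and so only finitely many points with non-trivial stabilizer. By Lemma \ref{limits}, $C$ is obtained by gluing some of these points in pairs. This leaves finitely many possibilities for $C$. Since $Z$ is projective, $t|_Z$ is a finite morphism.

The variety $\overline{\mathcal M}_h$ has finite quotient singularities, so its boundary is the support of an effective Cartier divisor. Hence the open immersion $Z\cap\mathcal M_h\to Z$ is affine. In the composition
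$$
M(k)\longrightarrow Z\cap\mathcal M_h\longrightarrow Z\longrightarrow\mathcal A_h^*
$$
the two outer arrows are finite, so the composition is affine and quasi-finite. It is also the composition of $\varphi$ with the separated morphism $\mathcal A_h(k)^*\to\mathcal A_h^*$. Both properties therefore pass to $\varphi$. \hfill$\Box$

\section{Cohomology at infinite level}

We now prove Theorem A. Fix a prime $p$ and an integer $N\geq3$ prime to $p$.

\subsection{The Siegel tower}

Let $X_m$ be the minimal compactification of the Shimura variety of $\textup{GSp}_{2h}$ with principal level $Np^m$. It is a disjoint union of copies of $\mathcal A_h(Np^m)^*$. The maps $X_{m+1}\to X_m$ are finite, and \'etale over the interior.

Choose an isomorphism of fields $\mathbb C\cong\mathbb C_p$, and let $X_m^{ad}$ be the adic space over $\mathbb C_p$ associated with $X_m$. Let $\mathfrak o$ be the valuation ring of $\mathbb C_p$. An $\mathfrak o$-module is \emph{almost zero} if the maximal ideal annihilates it. A map is an \emph{almost isomorphism} if its kernel and cokernel are almost zero. We use the following results.

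\begin{itemize}
\item[(a)] There is a perfectoid space $X_\infty$ over $\mathbb C_p$ with $X_\infty\sim\varprojlim X_m^{ad}$ \cite[Theorems 3.1.2 and 4.1.1]{S3}. In particular, its underlying topological space is $|X_\infty|=\varprojlim|X_m^{ad}|$.

\item[(b)] If $X$ is a proper scheme over $\mathbb C_p$ and $\mathcal F$ is a constructible $\Fp$-sheaf on $X$, then
$$
H^i(X_{\et},\mathcal F)\otimes\mathfrak o/p\longrightarrow H^i(X^{ad}_{\et},\mathcal F\otimes\mathcal O^+/p)
$$
is an almost isomorphism \cite[Theorem 3.13]{S2}.

\item[(c)] \'Etale cohomology turns limits, in the sense of $\sim$, of quasi-compact and quasi-separated spaces into direct limits \cite[Theorem 7.17 and Corollary 7.18]{S1}.

\item[(d)] The completed residue fields of a perfectoid space are perfectoid. If $L$ is a perfectoid field over $\mathbb C_p$ and $\mathcal V$ is a finite rank $\Fp$-local system on $\textup{Spa}(L,L^+)$, then $H^b(\textup{Spa}(L,L^+)_{\et},\mathcal V\otimes\mathcal O^+/p)$ is almost zero for $b>0$. This follows from almost purity, applied to a finite Galois extension which trivializes $\mathcal V$ \cite[Corollary 6.7, Theorem 7.9 and Proposition 7.13]{S1}.

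\item[(e)] A spectral space of Krull dimension at most $r$ has cohomological dimension at most $r$ \cite{Sd}. The adic space of a projective variety of dimension $r$ is spectral of Krull dimension $r$ \cite[\S 1.8]{Hu}.
\end{itemize}

The next statement is due in essence to Scholze \cite[Corollary 4.2.2]{S3} and Reinecke \cite{Re}. We prove it in the form we need. A sheaf and its pullbacks are denoted by the same letter.

\begin{proposition}\label{siegel}
Let $\mathcal F$ be a constructible $\Fp$-sheaf on some $X_{m_0}$ which is supported on a closed subvariety $Y$ of dimension at most $r$. Then $\varinjlim_m H^i(X_m,\mathcal F)=0$ for $i>r$.
\end{proposition}

{\it Proof}. Denote the direct limit by $H$, and let $\mathcal G:=\mathcal F\otimes\mathcal O^+/p$ on $X_{\infty,\et}$. As in the proof of \cite[Theorem 4.2.1]{S3}, the facts (a), (b) and (c) give an almost isomorphism
$$
H\otimes\mathfrak o/p\longrightarrow H^i(X_{\infty,\et},\mathcal G).
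$$
The left hand side is a free $\mathfrak o/p$-module, so it is almost zero only if $H=0$. We show that the right hand side is almost zero.

Let $\lambda:X_{\infty,\et}\to|X_\infty|$ be the projection of sites. Let $x\in|X_\infty|$ have completed residue field $(L,L^+)$. The space $\textup{Spa}(L,L^+)$ is the limit of the rational neighbourhoods of $x$. By (c), the stalk of $R^b\lambda_*\mathcal G$ at $x$ is therefore
$$
H^b(\textup{Spa}(L,L^+)_{\et},\mathcal F\otimes\mathcal O^+/p).
$$
The map from $\textup{Spa}(L,L^+)$ to the scheme $X_{m_0}$ factors through $\textup{Spec}\,L$, so $\mathcal F$ pulls back to a local system. By (d) the stalk is almost zero for $b>0$. The Leray spectral sequence now shows that
$$
H^i(|X_\infty|,\lambda_*\mathcal G)\longrightarrow H^i(X_{\infty,\et},\mathcal G)
$$
is an almost isomorphism.

Let $Y_m\subset X_m$ be the preimage of $Y$. It has dimension at most $r$. The sheaf $\lambda_*\mathcal G$ is supported on the closed spectral subspace $\varprojlim|Y_m^{ad}|$ of $|X_\infty|$. A finite chain of proper specializations in this limit remains such a chain in $|Y_m^{ad}|$ for large $m$. So the limit has Krull dimension at most $r$, and (e) gives $H^i(|X_\infty|,\lambda_*\mathcal G)=0$ for $i>r$. \hfill$\Box$

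\subsection{Varieties over the Siegel tower}

\begin{proposition}\label{tower}
Let $M$ be a variety of dimension $d$ and $\varphi:M\to X_0$ a quasi-finite morphism. Put $M_m:=M\times_{X_0}X_m$, and let $i>d$.

\textup{(1)} We have $\varinjlim_m H^i_c(M_m)=0$.

\textup{(2)} If $\varphi$ is affine, then also $\varinjlim_m H^i(M_m)=0$.
\end{proposition}

{\it Proof}. Let $\varphi_m:M_m\to X_m$ be the projection.

(1) Since $\varphi$ is quasi-finite, $R\varphi_!\Fp$ is a single constructible sheaf $\mathcal F$, supported in dimension at most $d$. Its formation commutes with base change and $X_m$ is proper, so $H^i_c(M_m)=H^i(X_m,\mathcal F)$. Now apply Proposition \ref{siegel}.

(2) Consider the Leray spectral sequences
$$
E_2^{a,b}(m)=H^a(X_m,R^b\varphi_{m*}\Fp)\ \Longrightarrow\ H^{a+b}(M_m).
$$
The morphism $\varphi_m$ is affine and $\dim M_m\le d$. By Artin's theorem \cite[Th\'eor\`eme 3.1]{Ar}, the constructible sheaf $\mathcal F_m^b:=R^b\varphi_{m*}\Fp$ is supported in dimension at most $d-b$. For $m'\geq m$ the transition map on $E_2$-terms factors as
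$$
H^a(X_m,\mathcal F_m^b)\longrightarrow H^a(X_{m'},\mathcal F_m^b)\longrightarrow H^a(X_{m'},\mathcal F_{m'}^b).
$$
If $a>d-b$, then by Proposition \ref{siegel} any given class is killed by the first arrow once $m'$ is large. Hence $\varinjlim_m E_2^{a,b}(m)=0$ for $a+b>d$. Direct limits are exact, and the claim follows. \hfill$\Box$

\begin{corollary}\label{infinite}
Fix a strongly ramified cover and a finite index subgroup $\Gamma\subset\Mod_S$. Then for $i>d$
$$
\varinjlim_m H^i(M(Np^m))=0\qquad\text{and}\qquad\varinjlim_m H^i_c(M(Np^m))=0.
$$
If $S$ is closed, then also $\varinjlim_m H^i_c(\mathcal M_g(Np^m))=0$ for $i>d$.
\end{corollary}

{\it Proof}. Take $M=M(N)$ and the period map $\varphi:M\to\mathcal A_h(N)^*\subset X_0$. Proposition \ref{affine} shows that both parts of Proposition \ref{tower} apply. The image of $\varphi$ lies in the interior, and $M_m\to M$ is the covering given by the level $p^m$ structures on the Jacobian of $\Sigma$. The stabilizer in $\Gamma[N]$ of any such structure is the kernel of $\rho$ modulo $p^m$, which is $\Gamma[Np^m]$. So we can identify $M(Np^m)$ with a connected component of $M_m$, compatibly for all $m$.

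Extend a class on this component by zero. The extension vanishes on some $M_{m'}$, and so the original class vanishes on $M(Np^{m'})$.

For the last assertion take $h=g$ and the ordinary Torelli map $\mathcal M_g(N)\to\mathcal A_g(N)^*$. It is quasi-finite, so the same argument applies with Proposition \ref{tower}\,(1). \hfill$\Box$

\subsection{The proof of Theorem A}

For a finite $\Gamma$-module $V$ let $\widetilde H^i(V)$ be the direct limit of the groups $H^i(\Gamma';V)$ over all finite index subgroups $\Gamma'\subset\Gamma$. We have to show that $\widetilde H^i(V)=0$ for $i>d$.

Small enough subgroups act trivially on $V$, so we may assume that the action is trivial. Short exact sequences of coefficients give long exact sequences for $\widetilde H^*$. By induction on the order of $V$ it is thus enough to treat $V=\Fp$ for every prime $p$.

Let $c\in H^i(\Gamma';\Fp)$. Apply Corollary \ref{infinite} to $\Gamma'$. Since $M(Np^m)$ is then a classifying space for $\Gamma'[Np^m]$, the class $c$ vanishes on $\Gamma'[Np^m]$ for large $m$. This proves Theorem A. \hfill$\Box$

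\section{Growth of homology}

In this section we deduce Theorems B and C from Corollary \ref{infinite}.

\subsection{From infinite level to finite level}

We begin with a standard estimate from commutative algebra (compare \cite{Ro}). Let $R=\kappa[x_1,\ldots,x_D]$, where $\kappa$ is a field of characteristic $p$. For a power $q$ of $p$ put $R_q:=R/(x_1^q,\ldots,x_D^q)$.

\begin{lemma}\label{koszul}
For every finitely generated graded $R$-module $E$ and every $j\geq0$ we have $\dim_\kappa\Tor_j^R(R_q,E)=O(q^{D-j})$ as $q\to\infty$.
\end{lemma}

{\it Proof}. We may assume that $\kappa$ is infinite. The group in question is the Koszul homology $H_j(x_1^q,\ldots,x_D^q;E)$, which vanishes for $j>D$. We argue by induction on $D$, the case $D=0$ being clear.

The largest finite dimensional submodule of $E$ contributes $O(1)$ in each degree $j\le D$, so we may divide it out. Then a general linear form is not a zero divisor on $E$. A linear change of variables preserves the ideal $(x_1^q,\ldots,x_D^q)$, because $q$ is a power of $p$. So we may assume that this form is $x_D$. Then
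$$
H_j(x_1^q,\ldots,x_D^q;E)\cong H_j(x_1^q,\ldots,x_{D-1}^q;E/x_D^qE).
$$
The module $E/x_D^qE$ has a filtration with $q$ quotients, each isomorphic to $E/x_DE$. The latter is finitely generated over $\kappa[x_1,\ldots,x_{D-1}]$. By induction the dimension is at most $q\cdot O(q^{D-1-j})$. \hfill$\Box$

\begin{proposition}\label{iwasawa}
Let $\Delta$ be a group, $\rho:\Delta\to\textup{GL}_r(\mathbb Z)$ a representation, and $\Delta_m$ the kernel of $\rho$ modulo $p^m$. Let $C$ be a bounded chain complex of finitely generated free $\Fp[\Delta]$-modules, and put $C(m):=\Fp[\Delta/\Delta_m]\otimes_{\Fp[\Delta]}C$. Suppose that $\varprojlim_m H_j(C(m))=0$ for all $j>e$. Then for $i>e$
$$
\dim H_i(C(m))=O\big(p^{-m(i-e)}\,[\Delta:\Delta_m]\big).
$$
\end{proposition}

{\it Proof}. Let $K$ be the closure of $\rho(\Delta)$ in $\textup{GL}_r(\mathbb Z_p)$, a $p$-adic Lie group of some dimension $D$. Let $K_m$ be the kernel of reduction modulo $p^m$ in $K$, so that $\Delta/\Delta_m=K/K_m$. If $\mathfrak k$ is the Lie algebra of $K$, then $K_m=\exp(\mathfrak k\cap p^m\textup{Mat}_r(\mathbb Z_p))$ for large $m$. Hence there is an $m_0$ such that $K_{m_0}$ is a uniform pro-$p$ group and $K_m=K_{m_0}^{\,q}$ for all $m\geq m_0$, where $q:=p^{m-m_0}$. We replace $\Delta$ by $\Delta_{m_0}$ and $K$ by $K_{m_0}$. This does not change the complexes $C(m)$ for $m\geq m_0$, and now $[\Delta:\Delta_m]=q^D$.

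Let $\Omega:=\varprojlim\Fp[K/K_m]$ be the Iwasawa algebra, and write $\Omega_m:=\Fp[K/K_m]$. The complex $P:=\Omega\otimes_{\Fp[\Delta]}C$ is the inverse limit of the finite complexes $C(m)$. So $H_j(P)=\varprojlim H_j(C(m))=0$ for $j>e$. The part of $P$ in degrees $\geq e$ is therefore a free resolution of the finitely generated module $Q:=\textup{coker}(P_{e+1}\to P_e)$, and
$$
H_i(C(m))=\Tor^\Omega_{i-e}(\Omega_m,Q)\qquad(i>e).
$$

Filter $\Omega$, $\Omega_m$ and $Q$ by the powers of the maximal ideal of $\Omega$. If $a_1,\ldots,a_D$ are topological generators of $K$, then $\gr\Omega$ is the polynomial ring $R$ over $\Fp$ on the symbols $x_s$ of the elements $a_s-1$ \cite[Theorem 7.24]{DDMS}. The elements $(a_s-1)^q=a_s^q-1$ vanish in $\Omega_m$, so $\gr\Omega_m$ is a quotient of $R_q$. Both have dimension $q^D$, hence $\gr\Omega_m=R_q$.

Since $\Omega$ is complete, a finite graded free resolution of $\gr Q$ lifts to a filtered free resolution $T$ of $Q$ (see \cite{LO}). The finite dimensional filtered complex $\Omega_m\otimes_\Omega T$ has associated graded complex $R_q\otimes_R\gr T$. Passing to the associated graded complex does not decrease the dimension of homology. By Lemma \ref{koszul},
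$$
\dim\Tor^\Omega_{i-e}(\Omega_m,Q)\le\dim\Tor^R_{i-e}(R_q,\gr Q)=O(q^{D-(i-e)}).
$$
This is the claimed bound. \hfill$\Box$

\vspace{2ex}

We also need to compare Betti numbers under finite covers.

\begin{lemma}\label{covers}
Let $W'\to W$ be a regular cover of compact oriented $2d$-manifolds with boundary, with finite deck group $H$.

\textup{(1)} If $H$ is a $p$-group, then $b_i(W')\le|H|\,b_i(W)$.

\textup{(2)} For every $H$,
$$
b_i(W)\le|H|^{2d}\sum_{j\le i}b_j(W')\qquad\text{and}\qquad b_i(W)\le|H|^{2d}\sum_{j\geq i}b_j(W').
$$
\end{lemma}

{\it Proof}. (1) We have $H_i(W')=H_i(W;\Fp[H])$, and $\Fp[H]$ has a filtration with $|H|$ trivial one-dimensional quotients.

(2) For any $\Fp[H]$-module $V$ the bar resolution gives $\dim H^a(H;V)\le|H|^a\dim V$. So the first inequality follows from the spectral sequence
$$
H^a(H;H^j(W'))\Longrightarrow H^{a+j}(W).
$$
The same argument applies to the pairs $(W,\partial W)$ and $(W',\partial W')$. By Lefschetz duality $b_i(W)=\dim H^{2d-i}(W,\partial W)$, and likewise for $W'$. This gives the second inequality. \hfill$\Box$

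\subsection{The proof of Theorem B}

(1) Choose $N\in\{3,4\}$ prime to $p$. For a torsion free finite index subgroup of $\Mod_S$, a suitable thick part of the corresponding moduli space is a compact manifold with corners, and the moduli space is homeomorphic to its interior (\cite{Iv}, \cite[Theorem A]{Le}). Let $W$ be such a thick part of $M(N)$, let $\widetilde W$ be its universal cover, and let $W_m$ be the cover belonging to $\Gamma[Np^m]$. Then
$$
H^j(W_m)=H^j(M(Np^m)),\qquad H^j(W_m,\partial W_m)=H^j_c(M(Np^m)).
$$

Triangulate $W$. We apply Proposition \ref{iwasawa} to $\Delta=\Gamma[N]$ and its representation $\rho$, with $e=d$, and to each of the two complexes $C_*(\widetilde W;\Fp)$ and $C_*(\widetilde W,\partial\widetilde W;\Fp)$. The inverse limits of their homology groups are dual to the direct limits in Corollary \ref{infinite}, so the hypothesis holds. Put $w_m:=[\Gamma:\Gamma[Np^m]]$. For $j>d$ we get that both $b_j(W_m)$ and $\dim H_j(W_m,\partial W_m)$ are $O(p^{-m(j-d)}w_m)$. By Lefschetz duality the latter dimension is $b_{2d-j}(W_m)$. Thus
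\begin{equation}\label{aux}
b_i(\Gamma[Np^m])=O(p^{-m|i-d|}\,w_m)\qquad\text{for all } i\neq d.
\end{equation}

It remains to remove the auxiliary level $N$. For $p^m\geq3$ the group $\Gamma[Np^m]$ is normal in the torsion free group $\Gamma[p^m]$, and the quotient embeds in $\Sp_{2h}(\mathbb Z/N)$. In particular the quotient has bounded order, and $w_m=O(v_m)$. Apply Lemma \ref{covers}\,(2), using the first inequality if $i<d$ and the second if $i>d$. In either case only degrees at least as far from $d$ as $i$ occur on the right. So (\ref{aux}) gives
$$
b_i(\Gamma[p^m])=O(p^{-m|i-d|}\,v_m)\qquad\text{for } i\neq d.
$$
Finally, $\sum_i(-1)^ib_i(\Gamma[p^m])=\chi(\Gamma)\,v_m$. Hence
$$
b_d(\Gamma[p^m])=(-1)^d\chi(\Gamma)\,v_m+O(p^{-m}v_m).
$$
The left hand side is non-negative, so $(-1)^d\chi(\Gamma)=|\chi(\Gamma)|$.

(2) Now let $W$ be a thick part of $\mathcal M_g(N)$, let $\Delta=\Mod_S(N)$, and let $\rho$ be the action on $H_1(S;\mathbb Z)$. By the last assertion of Corollary \ref{infinite}, Proposition \ref{iwasawa} applies to the relative complex $C_*(\widetilde W,\partial\widetilde W;\Fp)$. Lefschetz duality gives the required bound for $b_i(\Mod_S(Np^m))$ when $i<d$. The first inequality of Lemma \ref{covers}\,(2) transfers it to $\Mod_S(p^m)$. \hfill$\Box$

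\vspace{2ex}

\noindent{\bf Remark}. The bound $d$ in Corollary \ref{infinite} is sharp. If $\varinjlim_m H^d(M(Np^m))$ were zero as well, Proposition \ref{iwasawa} with $e=d-1$ would give $b_d(\Gamma[Np^m])=o(w_m)$. Together with (\ref{aux}) this contradicts $\chi(\Gamma)\neq0$. So $d$ is exactly the top degree in which the Prym tower has cohomology at infinite level.

\subsection{The proof of Theorem C}

By Lemma \ref{cover} we can choose a strongly ramified cover whose deck group $G$ is a $p$-group. Let $\pi'\subset\pi=\pi_1(S)$ be the corresponding subgroup.

We claim that $\Gamma/\Gamma[p^m]$ is a $p$-group whenever $p^m\geq3$. Let $\tilde f$ be any lift of an element $f\in\Gamma$. It acts on
$$
H_1(\widetilde S;\Fp)=\pi'/\Phi,\qquad\Phi:=(\pi')^p[\pi',\pi'],
$$
as the restriction of an automorphism $\alpha$ of $\pi$ which represents $f$. By hypothesis $\alpha$ is trivial on $H_1(\pi;\Fp)$, the Frattini quotient of the finite $p$-group $\pi/\Phi$. By Burnside's theorem, $\alpha$ acts on $\pi/\Phi$ with $p$-power order. So $\tilde f$ acts with $p$-power order on $H_1(\widetilde S;\Fp)$, and hence on its quotient $H_1(\Sigma;\Fp)$. The kernel of $\Sp_{2h}(\mathbb Z/p^m)\to\Sp_{2h}(\Fp)$ is a $p$-group. Therefore the group of all lifts of elements of $\Gamma$ acts on $H_1(\Sigma;\mathbb Z/p^m)$ through a finite $p$-group. This group surjects onto $\Gamma/\Gamma[p^m]$, which proves the claim.

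Fix $m$. By the claim and the hypothesis on the chain, $\Gamma_j\subset\Gamma[p^m]$ for all large $j$. The quotient $\Gamma[p^m]/\Gamma_j$ is a $p$-group. Lemma \ref{covers}\,(1) and Theorem B give, for $i\neq d$,
$$
\limsup_{j\to\infty}\frac{b_i(\Gamma_j)}{[\Gamma:\Gamma_j]}\le\frac{b_i(\Gamma[p^m])}{[\Gamma:\Gamma[p^m]]}=O(p^{-m}).
$$
As $m$ is arbitrary, the limit is zero. For large $j$ the group $\Gamma_j$ is torsion free, so $\sum_i(-1)^ib_i(\Gamma_j)=\chi(\Gamma)[\Gamma:\Gamma_j]$. Hence the limit in degree $d$ is $(-1)^d\chi(\Gamma)=|\chi(\Gamma)|$.

Finally, let $t_i(\Gamma_j)$ be the minimal number of generators of the $p$-primary torsion subgroup of $H_i(\Gamma_j;\mathbb Z)$. By the universal coefficient theorem it is bounded both by $b_i(\Gamma_j)$ and by $b_{i+1}(\Gamma_j)$. At least one of the degrees $i$ and $i+1$ differs from $d$, so $t_i(\Gamma_j)=o([\Gamma:\Gamma_j])$. This completes the proof of Theorem C. \hfill$\Box$

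\begin{thebibliography}{99}

\bibitem{ABFG} M. Abert, N. Bergeron, M. Fr\k{a}czyk, D. Gaboriau, On homology torsion growth, J. Eur. Math. Soc. 27 (2025).

\bibitem{ACV} D. Abramovich, A. Corti, A. Vistoli, Twisted bundles and admissible covers, Comm. Algebra 31 (2003).

\bibitem{Ar} M. Artin, Th\'eor\`eme de finitude pour un morphisme propre; dimension cohomologique des sch\'emas alg\'ebriques affines, SGA 4, Expos\'e XIV, Lecture Notes in Math. 305, Springer, 1973.

\bibitem{AOS} G. Avramidi, B. Okun, K. Schreve, Mod $p$ and torsion homology growth in nonpositive curvature, Invent. Math. 226 (2021).

\bibitem{BLLS} N. Bergeron, P. Linnell, W. L\"uck, R. Sauer, On the growth of Betti numbers in $p$-adic analytic towers, Groups Geom. Dyn. 8 (2014).

\bibitem{BH} J. Birman, H. Hilden, On isotopies of homeomorphisms of Riemann surfaces, Ann. of Math. 97 (1973).

\bibitem{CE} F. Calegari, M. Emerton, Completed cohomology -- a survey, in: Non-abelian fundamental groups and Iwasawa theory, Cambridge Univ. Press, 2012.

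\bibitem{CV} L. Caporaso, F. Viviani, Torelli theorem for stable curves, J. Eur. Math. Soc. 13 (2011).

\bibitem{CG} J. Cheeger, M. Gromov, Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds, J. Differential Geom. 21 (1985).

\bibitem{DDMS} J. Dixon, M. du Sautoy, A. Mann, D. Segal, Analytic pro-$p$ groups, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem{FM} B. Farb, H. Masur, Teichm\"uller geometry of moduli space, II: $\mathcal M(S)$ seen from far away, Contemp. Math. 510 (2010).

\bibitem{FP} N. Fullarton, A. Putman, The high-dimensional cohomology of the moduli space of curves with level structures, J. Eur. Math. Soc. 22 (2020).

\bibitem{GH} G. Gonz\'alez-D\'iez, W. Harvey, Moduli of Riemann surfaces with symmetry, in: Discrete groups and geometry, Cambridge Univ. Press, 1992.

\bibitem{Gr} M. Gromov, K\"ahler hyperbolicity and $L_2$-Hodge theory, J. Differential Geom. 33 (1991).

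\bibitem{Ha} J. Harer, The virtual cohomological dimension of the mapping class group of an orientable surface, Invent. Math. 84 (1986).

\bibitem{HZ} J. Harer, D. Zagier, The Euler characteristic of the moduli space of curves, Invent. Math. 85 (1986).

\bibitem{Hu} R. Huber, \'Etale cohomology of rigid analytic varieties and adic spaces, Vieweg, 1996.

\bibitem{Iv} N. V. Ivanov, Complexes of curves and the Teichm\"uller modular group, Russian Math. Surveys 42 (1987).

\bibitem{Le} E. Leuzinger, Reduction theory for mapping class groups and applications to moduli spaces, J. Reine Angew. Math. 649 (2010).

\bibitem{LO} H. Li, F. van Oystaeyen, Zariskian filtrations, Kluwer, 1996.

\bibitem{Lo} E. Looijenga, Smooth Deligne--Mumford compactifications by means of Prym level structures, J. Algebraic Geom. 3 (1994).

\bibitem{Lu} W. L\"uck, Approximating $L^2$-invariants by their finite-dimensional analogues, Geom. Funct. Anal. 4 (1994).

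\bibitem{MH} C. Maclachlan, W. Harvey, On mapping-class groups and Teichm\"uller spaces, Proc. London Math. Soc. 30 (1975).

\bibitem{Mc} C. McMullen, The moduli space of Riemann surfaces is K\"ahler hyperbolic, Ann. of Math. 151 (2000).

\bibitem{Na} Y. Namikawa, On the canonical holomorphic map from the moduli space of stable curves to the Igusa monoidal transform, Nagoya Math. J. 52 (1973).

\bibitem{Od} T. Oda, \'Etale homotopy type of the moduli spaces of algebraic curves, in: Geometric Galois actions 1, Cambridge Univ. Press, 1997.

\bibitem{Pa} L. Paris, Residual $p$ properties of mapping class groups and surface groups, Trans. Amer. Math. Soc. 361 (2009).

\bibitem{Re} E. Reinecke, The cohomology of the moduli space of curves at infinite level, preprint, 2019.

\bibitem{Ro} P. Roberts, Intersection theorems, in: Commutative algebra (Berkeley, 1987), Springer, 1989.

\bibitem{Sd} C. Scheiderer, Quasi-augmented simplicial spaces, with an application to cohomological dimension, J. Pure Appl. Algebra 81 (1992).

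\bibitem{S1} P. Scholze, Perfectoid spaces, Publ. Math. IH\'ES 116 (2012).

\bibitem{S2} P. Scholze, Perfectoid spaces: a survey, in: Current developments in mathematics 2012, Int. Press, 2013.

\bibitem{S3} P. Scholze, On torsion in the cohomology of locally symmetric varieties, Ann. of Math. 182 (2015).

\bibitem{Se} J.-P. Serre, Galois cohomology, Springer, 1997.

\end{thebibliography}

\end{document}
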